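# Complemented Hilbert spaces and the Dunford–Pettis property: the Sobolev spaces $W^{k,1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $k,n\in\mathbb N$, let $W^{k,1}(\mathbb T^n)$ be the Sobolev space of functions on the $n$-torus whose derivatives up to order $k$ are integrable. We prove that the formal inclusion $\ell^2\to\ell^q$ factors through $W^{k,1}(\mathbb T^n)$ whenever $n\ge2$, $2\le q<\infty$ and $q>4/(n-1)$. Hence this space fails the Dunford–Pettis property for every $n\ge 2$, and it contains a complemented copy of $\ell^2$ for every $n\ge4$. The last bound is sharp: if $n\le3$, then every operator from $W^{k,1}(\mathbb T^n)$ to $\ell^2$ is completely continuous, and every reflexive complemented subspace is finite-dimensional. The same thresholds hold on $\mathbb R^n$ and on bounded Lipschitz domains.

## 1. Introduction and main results

We study how Hilbert space can sit inside Sobolev spaces with an $L^1$-norm. The guiding question is a factorization problem.

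**Problem 1.1.** Let $k,n\in\mathbb N$ and $2\le q<\infty$, and let $J_q\colon\ell^2\to\ell^q$ be the formal inclusion. Decide whether there are bounded operators $A,B$ with $AB=J_q$:
$$
\begin{array}{ccc}
\ell^2&\xrightarrow{\quad J_q\quad}&\ell^q\\
{\scriptstyle B}\searrow&&\nearrow{\scriptstyle A}\\
&W^{k,1}(\mathbb T^n)&
\end{array}
$$
If so, we say that $J_q$ *factors through* $W^{k,1}(\mathbb T^n)$.

Recall that an operator is *completely continuous* if it sends weakly null sequences to norm null sequences. A Banach space has the *Dunford–Pettis property* if every weakly compact operator defined on it is completely continuous. A factorization as above rules this property out, because $A$ is weakly compact and $(Be_j)$ is weakly null. A factorization with $q=2$ is the same thing as a complemented copy of $\ell^2$. Thus Problem 1.1 bears on two basic questions: *does $W^{k,1}$ have the Dunford–Pettis property, and does it have an infinite-dimensional complemented Hilbertian subspace?*

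For $n=1$ the space is isomorphic to $L^1$, so the answers are yes and no, respectively. For $n\ge2$ it is not an $L^1$-space. This goes back to S. V. Kislyakov [7], and A. Pełczyński and M. Wojciechowski [12] showed that it is not even isomorphic to a Banach lattice. Such results leave both questions undecided. Indeed, J. Bourgain [2] proved that $C^k(\mathbb T^n)$ and its dual have the Dunford–Pettis property in every dimension (the Sobolev spaces in the title of [2] carry the supremum norm). See also F. Mason [9] for the related Lipschitz-free spaces over $\mathbb R^n$.

The closest earlier work is [11]. There, Pełczyński and Wojciechowski determined which *anisotropic* Sobolev spaces admit a *translation-invariant* projection onto an infinite-dimensional Hilbertian subspace. The spaces $W^{k,1}(\mathbb T^n)$ admit no such projection. To the best of our knowledge, both questions have remained open for these spaces for all $n\ge2$. We refer to the survey [13] for background, and to [5] for recent work on diagonal operators on martingale models of Sobolev spaces.

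Our main result answers both questions. Unlike the invariant version, the second one has an answer that depends on the dimension.

**Theorem 1.2.** *Let $k,n\in\mathbb N$.*

*(i) If $n\ge2$, $2\le q<\infty$ and $q>4/(n-1)$, then $J_q$ factors through $W^{k,1}(\mathbb T^n)$.*

*(ii) If $n\le3$, then every bounded operator $W^{k,1}(\mathbb T^n)\to\ell^2$ is completely continuous. In particular, $J_2$ does not factor through $W^{k,1}(\mathbb T^n)$.*

*Remark 1.3.* For $n\ge4$, every $J_q$ factors, and for $n=3$, $J_q$ factors exactly when $q>2$. For $n=2$, we do not decide the range $2<q\le4$, which is not needed for either question. The threshold between $n=3$ and $n=4$ reflects the integrability of $v\mapsto|v-\omega|^{-2}$ on the sphere $S^{n-1}$.

Part (i) is proved in Section 4. Its plan resembles that of T. Speckhofer's factorization theorem for Haar system Hardy spaces [15], whose probabilistic part builds on work of R. Lechner [8]. In [15], blocks on a single level are given random coefficients, and variance estimates show that one realization satisfies many approximate orthogonality relations at once. A bounded quantity is then stabilized across the levels.

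Here, a level is an annulus of frequencies. We first find a random block whose associated functional can be represented almost orthogonally to *any* prescribed direction. There are too many constraints for a union bound, so we use Šidák's inequality in the manner of E. D. Gluskin [4]. We then place such blocks on widely separated levels and use that the *direction* of $\nabla^kf$ stabilizes across them.

Part (ii) is proved in Section 5, together with the following consequence.

**Corollary 1.4.** *Let $k,n\in\mathbb N$, and let $\Omega$ be $\mathbb T^n$, $\mathbb R^n$, or a bounded Lipschitz domain in $\mathbb R^n$.*

*(i) $W^{k,1}(\Omega)$ has the Dunford–Pettis property if and only if $n=1$.*

*(ii) $W^{k,1}(\Omega)$ has an infinite-dimensional reflexive complemented subspace if and only if $n\ge4$. Every such subspace is isomorphic to $\ell^2$.*

## 2. Preliminaries

### 2.1. Notation and basic definitions

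All function spaces are real, and $\mathrm i$ is the imaginary unit. The torus $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$ and the sphere $S^{n-1}$ carry their invariant probability measures. Constants $C,c>0$ may change from line to line. Unless indicated otherwise, they depend only on $k$, $n$ and the exponent $q$ or $\alpha$ under consideration.

Let $E$ be the Euclidean space of symmetric $k$-tensors over $\mathbb R^n$, with $\langle\xi^{\otimes k},\zeta^{\otimes k}\rangle=(\xi\cdot\zeta)^k$. We extend the inner product bilinearly to complex tensors. For a unit vector $V\in E$, let $P_V$ be the orthogonal projection onto $V^\perp$. Put
$$w(\xi)=(\xi/|\xi|)^{\otimes k},\qquad \xi\in\mathbb R^n\setminus\{0\}.$$
The $k$-th derivative $\nabla^kf$ takes values in $E$, and $\widehat{\nabla^kf}(\xi)=(\mathrm i|\xi|)^k\hat f(\xi)\,w(\xi)$.

### 2.2. Sobolev spaces

Let $X$ be the space of mean-zero functions in $W^{k,1}(\mathbb T^n)$, with the norm $\|f\|_X=\|\nabla^kf\|_1$. By the Poincaré inequality, this is equivalent to the usual norm, and $W^{k,1}(\mathbb T^n)=\mathbb R\oplus X$. Functionals on $X$ are extended by zero on the constants.

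Choose $\chi\in C_c^\infty(\mathbb R^n)$ with $\sum_{m\in\mathbb Z^n}\chi^2(\cdot+2\pi m)=1$. The maps
$$
f\mapsto\chi f\qquad\text{and}\qquad h\mapsto\sum_{m\in\mathbb Z^n}(\chi h)(\cdot+2\pi m)\tag{2.1}
$$
factor the identity of $W^{k,p}(\mathbb T^n)$ through $W^{k,p}(\mathbb R^n)$ for every $1\le p\le\infty$.

**Proposition 2.1.** *Let $\mathcal K\subset W^{k,1}(\mathbb T^n)$ be relatively weakly compact, and let $\varepsilon>0$. There is $K<\infty$ such that for every $f\in\mathcal K$ there is $h$ with $\|f-h\|_{W^{k,1}}\le\varepsilon$ and $\|h\|_{W^{k,\infty}}\le K$.*

*Proof.* R. DeVore and K. Scherer [3] proved that, for $f\in W^{k,1}(\mathbb R^n)$ and $t>0$,
$$\inf_h\big(\|f-h\|_{W^{k,1}}+t\|h\|_{W^{k,\infty}}\big)\le C\sum_{l=0}^k\ \sup_{|M|\le t}\int_M|\nabla^lf|.$$
On a relatively weakly compact set, the right-hand side tends to zero uniformly as $t\to0$, by uniform integrability. Fix a small $t$, and transfer the conclusion to the torus by (2.1). ∎

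### 2.3. Representing fields

**Definition 2.2.** A field $F\in L^2(\mathbb T^n;E)$ *represents* $\mu\in X^*$ if $\mu(f)=\int\langle F,\nabla^kf\rangle$ for all smooth $f$.

The identity then extends to $W^{k,2}$, and to $W^{k,1}$ if $F$ is bounded. By the Hahn–Banach theorem, every $\mu\in X^*$ has a representing field with $\|F\|_\infty=\|\mu\|$. Parseval's identity gives
$$
\int\langle F,\nabla^kf\rangle=\sum_{\xi\ne0}(-\mathrm i|\xi|)^k\langle\hat F(\xi),w(\xi)\rangle\,\overline{\hat f(\xi)}.\tag{2.2}
$$

A *block* is a real trigonometric polynomial $u$ with mean zero. It defines the functional
$$\mu_u(f)=\sum_\xi|\xi|^k\hat u(\xi)\overline{\hat f(\xi)}.$$
By (2.2), $F$ represents $\mu_u$ if and only if
$$
\langle\hat F(\xi),w(\xi)\rangle=\mathrm i^k\hat u(\xi),\qquad\xi\neq0.\tag{2.3}
$$
In that case, $F(N\,\cdot)$ represents $\mu_{u(N\cdot)}$ for every $N\in\mathbb N$.

A *test sequence* is a weakly null sequence in $W^{k,4}(\mathbb T^n)$. We need an elementary case of the div-curl lemma of Murat and Tartar [10].

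**Lemma 2.3.** *Let $(g_j)$ be a test sequence, and let $(G_j)$ be a bounded sequence in $L^2(\mathbb T^n;E)$ such that every $G_j$ represents $0$. Then $\langle G_j,\nabla^kg_j\rangle\to0$ weakly in $L^{4/3}$.*

*Proof.* The products are bounded in $L^{4/3}$. For smooth $\varphi$, we have
$$\int\varphi\langle G_j,\nabla^kg_j\rangle=\int\langle G_j,\varphi\nabla^kg_j-\nabla^k(\varphi g_j)\rangle.$$
This tends to zero, since $\|g_j\|_{W^{k-1,2}}\to0$ by Rellich's theorem. ∎

### 2.4. Gaussian measure of slabs

Let $\gamma$ be the standard Gaussian measure on a finite-dimensional Euclidean space. A *slab* is a set $\{|\ell|\le t\}$, where $\ell$ is a linear functional. Šidák's inequality [14] states that
$$
\gamma(S_1\cap\dots\cap S_m)\ge\gamma(S_1)\cdots\gamma(S_m)\tag{2.4}
$$
for all slabs $S_1,\dots,S_m$.

## 3. Approximate orthogonality via random blocks

Condition (2.3) prescribes only one component of each $\hat F(\xi)$. We use the remaining freedom to make $F$ almost orthogonal to a given $V\in E$. This is expensive at frequencies where $w(\xi)$ is nearly parallel to $V$, but a random block puts little weight on them.

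**Proposition 3.1.** *Let $n\ge2$, and let $0\le\alpha<1$ satisfy $\alpha>(3-n)/2$. For every $j\in\mathbb N$, there is a block $u$ with $\|u\|_2=1$ and the following property. For every unit vector $V\in E$ and every $\rho\in[2^{-j},1]$, the functional $\mu_u$ has a representing field $F$ with mean zero such that*
$$\|F\|_\infty\le C\rho^{-\alpha}\qquad\text{and}\qquad\|\langle F,V\rangle\|_\infty\le C\rho^{1-\alpha}.$$
*The constant $C$ does not depend on $j$, $V$ or $\rho$.*

*Proof.* Put
$$L=2^j,\qquad\Sigma=\{\xi\in\mathbb Z^n:L\le|\xi|\le2L\},\qquad D=\#\Sigma,\qquad\kappa=\min(n-1,3).$$
Then $cL^n\le D\le CL^n$ and $\alpha>1-\kappa/2$.

**The multipliers.** For a unit vector $V\in E$, define the following functions of $\xi$:
$$t_V=\langle V,w\rangle,\qquad s_V=|V-t_Vw|,\qquad b_V=t_V(V-t_Vw),\qquad M_{V,\rho}=w-\frac{b_V}{s_V^2+\rho^2}.$$
Since $s_V^2=1-t_V^2$, we have
$$
\langle M_{V,\rho},w\rangle=1\qquad\text{and}\qquad\langle M_{V,\rho},V\rangle=\frac{t_V\rho^2}{s_V^2+\rho^2}.\tag{3.1}
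$$
Moreover, $M_{V,\rho}(-\xi)=(-1)^kM_{V,\rho}(\xi)$. Hence the multiplier $\mathrm i^kM_{V,\rho}$ sends real functions to real fields.

Let $V'$ be another unit vector with $|V-V'|\le3\rho$. Put $\sigma=(s_V^2+\rho^2)^{1/2}$ and $\sigma'=(s_{V'}^2+4\rho^2)^{1/2}$. Since $V-t_Vw=P_wV$, we have
$$|s_V-s_{V'}|\le3\rho,\qquad |b_V-b_{V'}|\le6\rho,\qquad |b_V|\le\sigma.$$
Thus $|\sigma-\sigma'|\le4\rho$ and $1/5\le\sigma'/\sigma\le5$. It follows that
$$
|M_{V,\rho}-M_{V',2\rho}|\le\frac{6\rho}{\sigma'^2}+\frac{\sigma\,|\sigma^2-\sigma'^2|}{\sigma^2\sigma'^2}\le\frac{C\rho}{s_V^2+\rho^2}.\tag{3.2}
$$

For $0\le l\le j$, fix a $2^{-l}$-net $\mathcal N_l$ in the unit sphere of $E$ with at most $(3\cdot2^l)^{\dim E}$ points. Fix also an orthonormal basis of $E$. With $\rho=2^{-l}$ and $V$ ranging over $\mathcal N_l$, let $\mathcal M_l$ consist of the following scalar functions on $\Sigma$:

- the function $\mathrm i^k\langle M_{V,\rho},V\rangle$;
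- if $l=0$, the coordinates of $\mathrm i^kM_{V,1}$;
- if $l\ge1$, the coordinates of $\mathrm i^k\rho\,(M_{V,\rho}-M_{V',2\rho})$, where $V'\in\mathcal N_{l-1}$ and $|V-V'|\le3\rho$.

Then $\#\mathcal M_l\le e^{C_1(l+1)}$ for some $C_1=C_1(k,n)$. By (3.1) and (3.2), each $m\in\mathcal M_l$ satisfies $|m|\le C\rho^2/(s_V^2+\rho^2)$ for the corresponding $V$.

**Variance estimates.** We claim that
$$
\#\{\xi\in\Sigma:s_V(\xi)\le r\}\le CDr^{\kappa},\qquad r\ge1/L.\tag{3.3}
$$
We may assume that $r\le1$. The number $s_V(\xi)$ is the sine of the angle between the lines $\mathbb RV$ and $\mathbb Rw(\xi)$, and this sine is a metric on lines. Suppose that $\xi$ and $\xi'$ belong to the set in (3.3), and let $\theta$ be the angle between them. Then
$$\sin^2\theta\le1-\cos^{2k}\theta=1-\langle w(\xi),w(\xi')\rangle^2\le4r^2.$$
So the set lies in a cylinder of length $4L$ and radius $4rL$. Such a cylinder contains at most $CL^nr^{n-1}$ lattice points, which proves (3.3).

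Splitting $\Sigma$ according to the dyadic size of $s_V/\rho$ and using $\kappa\le3$, we obtain
$$
\|m\|^2:=\sum_{\xi\in\Sigma}|m(\xi)|^2\le CD\sum_{p\ge0}2^{-4p}(2^{p-l})^\kappa\le CD\,2^{-\kappa l},\qquad m\in\mathcal M_l.\tag{3.4}
$$

Let $H$ be the $D$-dimensional space of blocks with spectrum in $\Sigma$, equipped with the $L^2$-norm, and let $\gamma$ be its standard Gaussian measure. Write $T_m$ for the Fourier multiplier with symbol $m$. For each $z\in\mathbb T^n$, the variable $u\mapsto T_mu(z)$ is a centered real Gaussian of variance at most $\|m\|^2$.

**Choice of a realization.** Let $\mathcal Z\subset\mathbb T^n$ be the uniform grid with $(16nL)^n\le CD$ points. By Bernstein's inequality, $\|h\|_\infty\le2\max_{\mathcal Z}|h|$ for all $h\in H$. For $K\ge2$, consider the slabs
$$\big\{u\in H:|T_mu(z)|\le K\sqrt{l+1}\,\|m\|\big\},\qquad 0\le l\le j,\quad m\in\mathcal M_l,\quad z\in\mathcal Z.$$
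Each has measure at least $1-e^{-K^2(l+1)/2}\ge\exp(-2e^{-K^2(l+1)/2})$. By (2.4), their intersection has measure at least
$$\exp\Big(-CD\sum_{l\ge0}e^{(C_1-K^2/2)(l+1)}\Big)\ge(2/3)^D,$$
provided that $K=K(k,n)$ is large enough. On the other hand,
$$\gamma\{\|u\|_2^2\le D/9\}\le e^{4D/9}\int_He^{-4\|u\|_2^2}\,d\gamma(u)=(e^{4/9}/3)^D<(2/3)^D.$$
Hence the intersection contains some $u_0$ with $\|u_0\|_2>\sqrt D/3$. By (3.4), the block $u=u_0/\|u_0\|_2$ satisfies
$$
\|T_mu\|_\infty\le C\sqrt{l+1}\;2^{-\kappa l/2},\qquad m\in\mathcal M_l,\quad0\le l\le j.\tag{3.5}
$$

**Construction of the fields.** Given $V$ and $\rho$, choose $0\le l\le j$ with $2^{-l}\le\rho<2^{-l+1}$. For $0\le p\le l$, choose $V_p\in\mathcal N_p$ with $|V_p-V|\le2^{-p}$. Then $|V_p-V_{p-1}|\le3\cdot2^{-p}$ for $p\ge1$.

Define $F$ by $\hat F=\mathrm i^kM_{V_l,2^{-l}}\,\hat u$. This field has mean zero, and it represents $\mu_u$ by (2.3) and (3.1). Write $M_{V_l,2^{-l}}$ as a telescoping sum along $V_0,\dots,V_l$. Since $\alpha\ge0$ and $\alpha>1-\kappa/2$, inequality (3.5) gives
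$$\|F\|_\infty\le C\sum_{p=0}^l\sqrt{p+1}\;2^{p(1-\kappa/2)}\le C2^{\alpha l}\le C\rho^{-\alpha}.$$
Using (3.5) once more, we get
$$\|\langle F,V\rangle\|_\infty\le\|\langle F,V_l\rangle\|_\infty+2^{-l}\|F\|_\infty\le C\sqrt{l+1}\;2^{-\kappa l/2}+C2^{(\alpha-1)l}\le C\rho^{1-\alpha}.\qquad∎$$

## 4. Stabilization of directions

After a block has been moved to a high level, the direction $V$ in Proposition 3.1 can be chosen locally.

**Lemma 4.1.** *Let $\alpha$, $j$ and $u$ be as in Proposition 3.1, and let $N\in\mathbb N$. For all $f\in X$, all smooth $\varphi\ge0$, all unit vectors $V\in E$ and all $\rho\in[2^{-j},1]$, we have*
$$|\mu_{u(N\cdot)}(\varphi f)|\le C\rho^{-\alpha}\Big(\int\varphi\,|P_V\nabla^kf|+\rho\int\varphi\,|\nabla^kf|+\frac{\|\varphi\|_{C^{k+1}}}{N}\|f\|_X\Big).$$

*Proof.* Let $F$ be the field given by Proposition 3.1, so that $F(N\cdot)$ represents $\mu_{u(N\cdot)}$. Write $\nabla^k(\varphi f)=\varphi\nabla^kf+R$. The inequality
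$$|\langle F,Z\rangle|\le|F|\,|P_VZ|+|\langle F,V\rangle|\,|Z|,\qquad Z\in E,$$
bounds the contribution of $\varphi\nabla^kf$ by the first two terms.

The remainder $R$ involves only derivatives of $f$ of order less than $k$, so $\|\nabla R\|_1\le C\|\varphi\|_{C^{k+1}}\|f\|_X$. Partition the torus into cubes of side $2\pi/N$. The field $F(N\cdot)$ has mean zero on each of them. The Poincaré inequality on these cubes gives
$$\Big|\int\langle F(N\cdot),R\rangle\Big|\le CN^{-1}\|F\|_\infty\|\nabla R\|_1.\qquad∎$$

Next, if averaging a field costs little $L^1$-norm, then the field is nearly parallel to its average. This is a familiar consequence of strict convexity; compare the flat and convex atoms in [1].

**Lemma 4.2.** *Let $p\ge0$ be a continuous function on $\mathbb T^n$ with $\int p=1$. Let $G\in L^1(\mathbb T^n;E)$ satisfy $\|G\|_1\le1$, and let $V$ be a measurable field of unit vectors with $p*G=|p*G|\,V$. Then*
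$$\iint p(x-y)\,|P_{V(x)}G(y)|\,dy\,dx\le\sqrt{2\big(\|G\|_1-\|p*G\|_1\big)}.$$

*Proof.* For $Z\in E$ and a unit vector $V$, we have
$$|P_VZ|^2=|Z|^2-\langle V,Z\rangle^2\le2|Z|\big(|Z|-\langle V,Z\rangle\big).$$
Apply the Cauchy–Schwarz inequality, and note that
$$\iint p(x-y)\big(|G(y)|-\langle V(x),G(y)\rangle\big)\,dy\,dx=\|G\|_1-\|p*G\|_1.\qquad∎$$

*Proof of Theorem 1.2 (i).* Put $\alpha=1-2/q$. The assumptions on $q$ say that $0\le\alpha<1$ and $\alpha>(3-n)/2$. For $j\in\mathbb N$, let $u^{(j)}$ be the block from Proposition 3.1. Let $p_t\geq 0$ be the heat kernel on $\mathbb T^n$, so that $\hat p_t(\xi)=e^{-t|\xi|^2}$.

We choose the levels inductively, starting with $s_1=1$. Given $s_j$, choose an integer $N_j\ge2^j\|p_{s_j}\|_{C^{k+1}}$ so large that the spectrum of $u_j=u^{(j)}(N_j\cdot)$ is disjoint from the spectra of $u_1,\dots,u_{j-1}$. Then choose $0<s_{j+1}\le s_j/2$ such that $2s_{j+1}|\xi|^2\le1$ on the spectrum of $u_j$. Put
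$$t_j=\sum_{l\ge j}s_l\le2s_j\qquad\text{and}\qquad\nu_j(f)=\mu_{u_j}(p_{t_{j+1}}*f).$$

Let $f\in X$ with $\|f\|_X\le1$, and write $f_j=p_{t_j}*f$ and $G_j=\nabla^kf_j$. Then $G_j=p_{s_j}*G_{j+1}$ and $\|G_j\|_1\le1$. Therefore
$$
d_j:=\|G_{j+1}\|_1-\|G_j\|_1\ge0\qquad\text{and}\qquad\sum_jd_j\le1.\tag{4.1}
$$

Fix $j$. Let $V$ be a measurable field of unit vectors with $G_j=|G_j|V$, and put $\varphi_x=p_{s_j}(x-\cdot)$. Since $\int\varphi_x\,dx=1$, we have
$$\nu_j(f)=\int\mu_{u_j}(\varphi_xf_{j+1})\,dx.$$
For each $x$, apply Lemma 4.1 with the direction $V(x)$ and with $\rho=\max(\sqrt{d_j},2^{-j})$. Integrating in $x$ and using Lemma 4.2, we obtain
$$|\nu_j(f)|\le C\rho^{-\alpha}\big(\sqrt{2d_j}+\rho+2^{-j}\big)\le C\rho^{1-\alpha}=C\rho^{2/q}.$$
By (4.1), it follows that
$$
\sum_j|\nu_j(f)|^q\le C\sum_j(d_j+4^{-j})\le C.\tag{4.2}
$$

Now put $g_j=(-\Delta)^{-k/2}u_j$. The spectra are disjoint, so the fields $\nabla^kg_j$ are orthonormal in $L^2$, and $\nu_j(g_l)=0$ for $l\ne j$. Moreover,
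$$\nu_j(g_j)=\sum_\xi e^{-t_{j+1}|\xi|^2}|\hat u_j(\xi)|^2\ge e^{-1}.$$
Define
$$Ba=\sum_ja_jg_j\qquad\text{and}\qquad Af=\big(\nu_j(f)/\nu_j(g_j)\big)_{j}.$$
Then $\|Ba\|_X\le\|\nabla^kBa\|_2=\|a\|_{\ell^2}$. The operator $A$ vanishes on constants and is bounded into $\ell^q$ by (4.2). Finally, $AB=J_q$. ∎

*Remark 4.3.* Each $\nu_j$ is integration against a trigonometric polynomial. By mollification and Fatou's lemma, (4.2) remains true if $\nabla^kf$ is merely a measure of total variation at most one. Hence Theorem 1.2 (i) also holds for $BV(\mathbb T^n)$ and its higher-order versions.

**Question 4.4.** *Does $J_q$ factor through $W^{k,1}(\mathbb T^2)$ for some $2<q\le4$?*

## 5. Reduction to convex functions

In Section 4, the curvature of the Euclidean norm on $E$ paid for the estimate (4.2). We now show that any such estimate with $q=2$ is paid for by the curvature of *some* convex function on $E$. In three dimensions, no convex function has enough of it. The reduction is in the spirit of the Bellman function method. For another use of homogeneous convex functions in $L^1$-estimates for derivatives, see B. Kirchheim and J. Kristensen [6].

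In the next two statements, $(\mu_j)$ is a weak\* null sequence in $X^*$ such that
$$
\|\mu_{j_1}+\dots+\mu_{j_N}\|\le\sqrt N\qquad\text{for all }N\in\mathbb N\text{ and }j_1<\dots<j_N.\tag{5.1}
$$
We fix representing fields $F_j$ of $\mu_j$ with $\|F_j\|_\infty\le1$, and a free ultrafilter $\mathcal U$ on $\mathbb N$. The symbol $\operatorname{Lim}$ denotes the weak limit along $\mathcal U$ of a bounded sequence in $L^{4/3}(\mathbb T^n)$, indexed by $j$. It preserves almost everywhere inequalities and commutes with multiplication by bounded functions.

**Lemma 5.1.** *For every $N\in\mathbb N$, there is a function $\Phi\colon\mathbb T^n\times E\to\mathbb R$ with the following properties. It is measurable in the first variable, and it is convex, positively homogeneous and $1$-Lipschitz in the second. For every test sequence $(g_j)$ and every $V\in E$,*
$$
\sqrt N\,\operatorname{Lim}\langle F_j,\nabla^kg_j\rangle\le2|V|+N\operatorname{Lim}\big[\Phi(\cdot,V+\nabla^kg_j)-\Phi(\cdot,V)\big]\quad\text{a.e.}\tag{5.2}
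$$

*Proof.* Let $\mathcal T_m$ be the countable set of increasing $m$-tuples of natural numbers, with $\mathcal T_0=\{\varnothing\}$. For $\mathbf j\in\mathcal T_N$, use (5.1) to choose a field $H_{\mathbf j}$ with $|H_{\mathbf j}|\le1$ that represents $N^{-1/2}(\mu_{j_1}+\dots+\mu_{j_N})$.

For shorter tuples, define $H_{\mathbf j}$ recursively as the weak\* limit in $L^\infty$ of $H_{(\mathbf j,j)}$ as $j\to\mathcal U$. Since $(\mu_j)$ is weak\* null, the field $H_{\mathbf j}$ represents $N^{-1/2}(\mu_{j_1}+\dots+\mu_{j_m})$ for every $\mathbf j\in\mathcal T_m$. Choose versions of these fields that are everywhere bounded by one, and put
$$\Psi_m(x,V)=\sup_{\mathbf j\in\mathcal T_m}\langle H_{\mathbf j}(x),V\rangle,\qquad\Phi=\frac1N\sum_{m=1}^N\Psi_m.$$
Only (5.2) requires proof.

Put $b=\operatorname{Lim}\langle F_j,\nabla^kg_j\rangle$, and let $\mathbf j\in\mathcal T_{m-1}$. The fields $H_{(\mathbf j,j)}-H_{\mathbf j}-N^{-1/2}F_j$ represent $0$, and $\operatorname{Lim}\langle H_{\mathbf j},\nabla^kg_j\rangle=0$. Lemma 2.3 therefore gives
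$$\langle H_{\mathbf j},V\rangle+N^{-1/2}b=\operatorname{Lim}\langle H_{(\mathbf j,j)},V+\nabla^kg_j\rangle\le\operatorname{Lim}\Psi_m(\cdot,V+\nabla^kg_j).$$
Taking the countable supremum over $\mathbf j$, we get
$$N^{-1/2}b\le\Psi_m(\cdot,V)-\Psi_{m-1}(\cdot,V)+\operatorname{Lim}\big[\Psi_m(\cdot,V+\nabla^kg_j)-\Psi_m(\cdot,V)\big].$$
Sum over $m=1,\dots,N$, and use $|\Psi_m(x,V)|\le|V|$. ∎

For $\mu\in X^*$, put $\|\mu\|_*=\sup\{\mu(f):\|\nabla^kf\|_2\le1\}$.

**Proposition 5.2.** *If $n=3$, then $\liminf_j\|\mu_j\|_*=0$.*

*Proof.* Put $c_j(\xi)=\langle\hat F_j(\xi),w(\xi)\rangle$ for $\xi\ne0$. By (2.2), we have $c_j(\xi)\to0$ for every $\xi$, and
$$
\|\mu_j\|_*^2\le\sum_{\xi\ne0}|c_j(\xi)|^2\le1.\tag{5.3}
$$
Fix $0<\eta<1$ and $N\in\mathbb N$, and let $\Phi$ be given by Lemma 5.1. The constants $C$ and $c$ below are independent of $\eta$ and $N$.

**Smoothing.** Fix a smooth probability density $\psi$ supported in the unit ball of $E$. For $\delta>0$, put
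$$\Phi_\delta(x,V)=\int_E\Phi(x,V+\delta W)\psi(W)\,dW.$$
This function is smooth in $(V,\delta)$, and it is convex and $1$-Lipschitz in each of these two variables. Its derivatives in $V$ satisfy $\|D^2\Phi_\delta\|\le C\delta^{-1}$ and $\|D^3\Phi_\delta\|\le C\delta^{-2}$. By homogeneity, $\Phi_\delta(x,tV)=t\,\Phi_{\delta/t}(x,V)$ for $t>0$. Differentiating twice at $t=1$ gives
$$
D^2\Phi_\delta(x,V)[V,V]=\delta^2\,\partial_\delta^2\Phi_\delta(x,V).\tag{5.4}
$$

Put $\delta_0=\exp(-\eta^{-2})$. Then $\int_{\delta_0}^1\partial_\delta^2\Phi_\delta\,d\delta\le2$, whereas $\int_{\delta_0}^1\delta^{-1}d\delta=\eta^{-2}$. Hence we can fix $\delta\in[\delta_0,1]$ such that
$$
\delta\int_{S^2}\int_{\mathbb T^3}\partial_\delta^2\Phi_\delta(x,w(v))\,dx\,dv\le2\eta^2.\tag{5.5}
$$

**An upper bound for the curvature.** For $v\in S^2$, let $E_v$ be the range of the differential of $w\colon S^2\to E$ at $v$. This differential is $\sqrt k$ times an isometry, and $E_v\perp w(v)$. Decompose $Z\in E$ orthogonally as $Z=Z_0+Z_1+Z_2$, where $Z_0\in\mathbb Rw(v)$, $Z_1\in E_v$, and $Z_2$ is orthogonal to both spaces. Define
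$$Q_v(Z)=\eta^2\delta\,|Z_0|^2+|Z_1|^2+\delta^{-1}|Z_2|^2.$$
Evaluating all derivatives at $(x,w(v))$, put
$$\lambda(x,v)=\eta^{-2}\delta\,\partial_\delta^2\Phi_\delta+\operatorname{tr}\big(D^2\Phi_\delta|_{E_v}\big)+\delta\,\|D^2\Phi_\delta\|.$$
By convexity and (5.4), this function is nonnegative and bounded. Since the Hessian is positive semidefinite, (5.4) also yields
$$
D^2\Phi_\delta[Z,Z]\le3\sum_{l=0}^2D^2\Phi_\delta[Z_l,Z_l]\le3\lambda(x,v)\,Q_v(Z).\tag{5.6}
$$

The chain rule for the spherical Laplacian in $v$ reads
$$\Delta_{S^2}\big[\Phi_\delta(x,w(v))\big]=k\operatorname{tr}\big(D^2\Phi_\delta|_{E_v}\big)+\langle D\Phi_\delta,\Delta_{S^2}w(v)\rangle.$$
The left-hand side has integral zero over $S^2$, and the last term is bounded by $C$. So the integral of the trace is at most $C$. Together with (5.5), this shows that
$$
\int_{S^2}\int_{\mathbb T^3}\lambda(x,v)\,dx\,dv\le C.\tag{5.7}
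$$

**Choice of the test sequence.** Fix $v\in S^2$. Define real mean-zero functions $g_j$ by
$$\widehat{\nabla^kg_j}(\xi)=\frac{c_j(\xi)}{Q_v(w(\xi))}\,w(\xi),\qquad\xi\ne0.$$
The map $F_j\mapsto\nabla^kg_j$ is a Fourier multiplier whose symbol is even, smooth away from zero, and homogeneous of degree zero. The eigenvalues of $Q_v$ lie in $[\eta^2\delta_0,\delta_0^{-1}]$. Hence the periodic Mikhlin theorem gives $\|\nabla^kg_j\|_4\le C(\eta)$, uniformly in $v$ and $N$. Since $c_j(\xi)\to0$, the sequence $(g_j)$ is a test sequence.

Let $\mathsf Q_v$ be the symmetric operator associated with the form $Q_v$. By (2.2), the field $\mathsf Q_v\nabla^kg_j-F_j$ represents $0$. Thus Lemma 2.3 gives
$$b:=\operatorname{Lim}\langle F_j,\nabla^kg_j\rangle=\operatorname{Lim}Q_v(\nabla^kg_j).$$
By Parseval's identity,
$$
\int b=\lim_{j\to\mathcal U}\sum_{\xi\ne0}\frac{|c_j(\xi)|^2}{Q_v(w(\xi))}.\tag{5.8}
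$$

Let $\tau>0$. Apply (5.2) to the test sequence $(\tau N^{-1/2}g_j)$ and to $V=w(v)+\delta W$, and average against $\psi(W)\,dW$. The bracket in (5.2) is $2$-Lipschitz in $V$, uniformly in $x$ and $j$. Its average is therefore a uniform limit of finite convex combinations, so averaging commutes with $\operatorname{Lim}$. We obtain
$$\tau b\le4+N\operatorname{Lim}\big[\Phi_\delta(\cdot,w(v)+\tau N^{-1/2}\nabla^kg_j)-\Phi_\delta(\cdot,w(v))\big].$$

Now use Taylor's formula. The linear term has weak limit zero, and the quadratic term is controlled by (5.6). Hence
$$
\tau b\le4+2\tau^2\lambda(\cdot,v)\,b+\tau^3N^{-1/2}R,\tag{5.9}
$$
where $R=C\delta^{-2}\operatorname{Lim}|\nabla^kg_j|^3$ satisfies $\|R\|_1\le C(\eta)$. Outside a single null set, (5.9) holds for all rational $\tau>0$, and so for all $\tau>0$. At points where $b\ge1$, take $\tau=8/b$. This shows that
$$
b\le1+32\,\lambda(\cdot,v)+128\,N^{-1/2}R\quad\text{a.e.}\tag{5.10}
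$$

**Averaging over the sphere.** Integrate (5.10) over $\mathbb T^3$, insert (5.8), and integrate over $v\in S^2$. By (5.3), the sums in (5.8) are uniformly bounded and equicontinuous in $v$. We may therefore interchange the limit and the integral. By (5.7),
$$
\lim_{j\to\mathcal U}\sum_{\xi\ne0}|c_j(\xi)|^2\int_{S^2}\frac{dv}{Q_v(w(\xi))}\le C+C(\eta)N^{-1/2}.\tag{5.11}
$$

Put $r=|v-\xi/|\xi||$. Since $w$ is smooth on $S^2$, the components of $Z=w(\xi)$ satisfy $|Z_0|\le1$, $|Z_1|\le Cr$ and $|Z_2|\le Cr^2$. Consequently,
$$Q_v(w(\xi))\le C\big(\eta^2\delta+r^2+r^4/\delta\big)\le Cr^2\qquad\text{if }\ \eta\sqrt\delta\le r\le\sqrt\delta.$$
On $S^2$, the variable $r$ has density $r/2$ on $[0,2]$. Hence the integral in (5.11) is at least $c\log(1/\eta)$. By (5.3),
$$c\log(1/\eta)\,\liminf_j\|\mu_j\|_*^2\le C+C(\eta)N^{-1/2}.$$
Let first $N\to\infty$ and then $\eta\to0$. ∎

*Proof of Theorem 1.2 (ii).* Averaging over the extra variables shows that $W^{k,1}(\mathbb T^n)$ is complemented in $W^{k,1}(\mathbb T^3)$. So we may assume that $n=3$, and it suffices to consider an operator $T\colon X\to\ell^2$ with $\|T\|\le1$.

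Suppose that $(f_j)$ is weakly null in $X$ and that $\|Tf_j\|\ge2\varepsilon>0$ for all $j$. After passing to a subsequence, there are disjointly supported unit vectors $y_j\in\ell^2$ with $\langle Tf_j,y_j\rangle\ge\varepsilon$. The functionals $\mu_j=T^*y_j$ are weak\* null and satisfy (5.1).

By Proposition 2.1, there are $K<\infty$ and functions $h_j$ with $\|\nabla^k(f_j-h_j)\|_1\le\varepsilon/2$ and $\|\nabla^kh_j\|_2\le K$. Then $\mu_j(h_j)\ge\varepsilon/2$, so $\|\mu_j\|_*\ge\varepsilon/(2K)$ for all $j$. This contradicts Proposition 5.2. ∎

*Proof of Corollary 1.4.* If $\Omega\subset\mathbb R^n$, then after a translation and a dilation, $\Omega$ contains the support of $\chi$ in (2.1). So in every case, $W^{k,1}(\Omega)$ contains a complemented copy of $W^{k,1}(\mathbb T^n)$. By Theorem 1.2 (i), it fails the Dunford–Pettis property for $n\ge2$ and contains a complemented copy of $\ell^2$ for $n\ge4$. For $n=1$, it is isomorphic to $L^1$. This proves (i) and the existence statement in (ii).

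Now let $P$ be a projection of $W^{k,1}(\Omega)$ onto an infinite-dimensional reflexive subspace $Y$. We first check that the identity of $Y$ factors through $W^{k,1}(\mathbb T^n)$.

- If $\Omega$ is a bounded Lipschitz domain, there is a bounded linear extension operator $W^{k,1}(\Omega)\to W^{k,1}(\mathbb R^n)$ [16, Chapter VI]. Follow it by a cutoff and regard the result as a function on a large torus. Restriction to $\Omega$ is a left inverse.
- If $\Omega=\mathbb R^n$, weak compactness implies that the derivatives of functions in the unit ball of $Y$ have uniformly small integrals outside large balls. So $y\mapsto P(\varphi y)$ is invertible on $Y$ for a suitable cutoff $\varphi\in C_c^\infty(\mathbb R^n)$. This map factors through the Sobolev space of a large torus.

We may therefore assume that $\Omega=\mathbb T^n$. By Proposition 2.1, there is $K<\infty$ such that every $y$ in the unit ball of $Y$ satisfies $\|y-Ph\|\le1/2$ for some $h$ with $\|h\|_{W^{k,2}}\le K$. By iteration, $P$ maps the Hilbert space $W^{k,2}(\mathbb T^n)$ onto $Y$. Hence $Y$ is isomorphic to $\ell^2$. Since $P$ is the identity on $Y$, it is not completely continuous, and Theorem 1.2 (ii) forces $n\ge4$. ∎

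Theorem 1.2 (i) shows that the identity of $\ell^2_m$ factors through $W^{k,1}(\mathbb T^3)$ with constant $C_\varepsilon m^\varepsilon$ for every $\varepsilon>0$. Our obstruction is infinite-dimensional, and it leaves the following open.

**Question 5.3.** *Are the spaces $\ell^2_m$, $m\in\mathbb N$, uniformly complemented in $W^{k,1}(\mathbb T^3)$?*
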